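# Dimension-free maximal inequalities for convex bodies from Bayesian estimation lower bounds

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the Hardy–Littlewood maximal operator of a convex body in high dimensions. In 1986, Bourgain and Carbery showed that for $p>3/2$ its $L^p$ norm is bounded independently of the symmetric body and of the dimension. Since then, smaller exponents have been reached only for particular families of bodies. Building on the Bayesian method of Li and Zadik, we reduce maximal inequalities to lower bounds on the error of estimating a random point of the body from a Gaussian observation. This has two consequences.

- For every centered convex body, and every centered log-concave measure, a dimension-free $L^p$ bound holds for all $p>17/12$. Thus $3/2$ is not the critical exponent.
- For every unconditional convex body, and every unconditional log-concave measure, a dimension-free bound holds for all $p>1$, with a constant polynomial in $p/(p-1)$. This contains Müller's theorem for $\ell_q$ balls and Bourgain's theorem for the cube.

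For general bodies, the range $1<p\le 17/12$ remains open.

## 1 Introduction

Maximal inequalities are basic tools in harmonic analysis, and their dependence on the dimension is closely tied to convex geometry. For a probability measure $\mu$ on $\mathbb R^n$ and $X\sim\mu$, set
$$M_\mu f(y)=\sup_{r>0}\mathbb E\,|f(y+rX)|.$$
When $\mu$ is uniform on a convex body $K$, this is the Hardy–Littlewood maximal operator $M_K$.

**Stein's problem and the exponent $3/2$.** Stein [20] proved that for Euclidean balls and every $p>1$, the norm of $M_K$ on $L^p(\mathbb R^n)$ is bounded independently of $n$. The resulting problem is whether the same holds uniformly over all symmetric convex bodies. Bourgain [3] proved it for $p\ge2$. Bourgain [4] and Carbery [7] then independently reached $p>3/2$.

Their arguments rely on Fourier decay of order $|\xi|^{-1}$. The sphere in $\mathbb R^3$ has the same decay, and its maximal operator is unbounded for $p\le3/2$, so this input cannot give more. To our knowledge, no dimension-free bound for general bodies was known at any $p\le3/2$. See [10] for a survey.

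**Special bodies.** Müller [17] obtained all $p>1$, with a constant depending on the largest hyperplane projection of the normalized body. This covers $\ell_q$ balls for fixed $q<\infty$. Bourgain [5] later settled the cube by exploiting its product structure. We are not aware of an earlier result covering all unconditional bodies. The endpoint $p=1$ is out of reach, since the weak type $(1,1)$ constants of cubes are unbounded [1].

### 1.1 Main contribution

Li and Zadik [15] prove functional inequalities for a log-concave measure by using it as a prior and showing that an associated estimation task is impossible. We apply this strategy to maximal inequalities.

**The Bayesian estimation task.** A statistician observes $Y=X+S^{-1/2}G$, where $X\sim\mu$, $G$ is standard Gaussian, and $S$ is a diagonal matrix of signal-to-noise ratios (SNRs). Estimating $X_i$ by $Y_i$ ignores the prior and has mean-square error $1/S_i$. We ask what fraction of this error the optimal estimator can remove, and call that fraction the *deficit*.

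#### 1.1.1 The main reduction

**Theorem 1.1** (informal version of Theorem 3.1 and Lemma 4.3). *If, for some $b\in(0,1]$, the deficit at noise level $\sigma$ is $O(\sigma^b)$ in a suitable weighted average, then $M_\mu$ satisfies a dimension-free $L^p$ bound for all $p>\frac{3-2b}{2-b}$.*

The trivial bound on the deficit corresponds to $b=0$ and the exponent $3/2$. Any power saving goes below $3/2$, and $b=1$ gives the full range.

#### 1.1.2 Maximal inequalities from estimation lower bounds

The argument has three steps.

- **Step 1.** Prove that the prior barely helps the statistician at high SNR.
- **Step 2.** Deduce that a small amount of added Gaussian noise cannot be detected once a function has been averaged over $\mu$.
- **Step 3.** Chain over noise levels. At noise level $\sigma$, only about $1/\sigma$ radii in each dyadic range need to be considered.

**Unconditional measures.** Here Step 1 is a one-dimensional calculation, and it gives $b=1$.

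**General measures.** Here a single direction can have a large deficit. For instance, in isotropic position the density proportional to $e^{-x_1}\mathbf 1\{x_1\ge x_2^2+\dots+x_n^2\}$ lies very close to a paraboloid, so the other coordinates provide a second measurement of $x_1$. We therefore adapt the SNRs to the function being averaged, and prove an averaged deficit bound for arbitrary $S$ (Theorem 4.4). This is the main technical result. It uses the recently proved Kannan–Lovász–Simonovits (KLS) theorem [2, 6, 19].

#### 1.1.3 Relation to earlier methods

From [15] we take the overall strategy, the use of strongly log-concave posteriors, and the use of Gaussian integration by parts to build certificates in the sense of Sohn and Wein [18]. Lemma 7.1 is a second-order form of the implication from a Poincaré inequality to an estimation lower bound in [12, 15].

Lemma 4.3 adapts the construction of Stein kernels in [9]. Lemma 7.2 is a variant of the transport arguments in [8, 23], using Knothe's map [13]. The $L^2$ estimate for the finest scales in Section 5 is Bourgain's [3].

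### 1.2 Notation

Log-concave measures are assumed to have densities. A measure is *isotropic* if it is centered with identity covariance. It is *unconditional* if it is invariant under all coordinate sign changes in some basis. We write $A\lesssim B$ if $A\le CB$ for a universal constant $C$.

The symbol $|\cdot|$ denotes Euclidean norm, volume, or cardinality, and $|x|_S^2=\langle x,Sx\rangle$. Differential entropy is $\mathsf h$. A *dyadic* number is an integer power of $2$. The class $\mathcal A$ consists of the smooth functions that are bounded together with each of their derivatives. Standard facts (F1)–(F5) are collected in Appendix A.

## 2 Getting started

The $L^p$ norm of $M_\mu$ is unchanged when $\mu$ is replaced by an invertible linear image. We therefore take $\mu$ isotropic and log-concave in all proofs. Throughout, $X\sim\mu$, and $G$ is an independent standard Gaussian vector.

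**Definition 2.1** (deficit). Fix an orthonormal basis and $S=\operatorname{diag}(S_1,\dots,S_n)$ with all $S_k>0$. With $Y=X+S^{-1/2}G$, set
$$d_i(S)=1-S_i\,\mathbb E\operatorname{Var}(X_i\mid Y).$$

By orthogonality of conditional expectation,
$$d_i(S)=S_i\,\mathbb E\big(Y_i-\mathbb E[X_i\mid Y]\big)^2\in[0,1].\tag{1}$$

The following notion connects deficits to maximal functions.

**Definition 2.2** (certificate). A *certificate at noise level $\sigma>0$* is a square-integrable random vector $V=V(X,G)$ such that
$$\mathbb E\,\Delta\phi(X+\sigma G)=\mathbb E\langle V,\nabla\phi(X+\sigma G)\rangle\qquad\text{for all }\phi\in\mathcal A.$$
Define
$$\eta_\mu(\sigma)=\sigma^2\sup_{\Lambda\succeq0,\ \operatorname{tr}\Lambda=1}\ \inf_V\ \mathbb E\langle V,\Lambda V\rangle,$$
where the infimum is over certificates at noise level $\sigma$.

Gaussian integration by parts shows that $G/\sigma$ is a certificate, so $\eta_\mu\le1$. It is important that $V$ may depend on $\Lambda$.

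## 3 Main result: a general reduction

**Theorem 3.1.** *Let $\mu$ be isotropic and log-concave. Suppose that $\eta_\mu(\sigma)\le A\sigma^b$ for $0<\sigma\le1$, where $A\ge1$ and $0<b\le1$. Put $p_b=\frac{3-2b}{2-b}$.*

1. *For every measurable set $D$ and every $0<\alpha\le1$,*
$$|\{M_\mu\mathbf 1_D>\alpha\}|\lesssim A\,\alpha^{-p_b}\log^7(e/\alpha)\,|D|.$$
2. *For every $p>p_b$, we have $\|M_\mu f\|_p\le C(p,b)A^{1/p}\|f\|_p$. Moreover, $C(p,1)\lesssim\big(\frac p{p-1}\big)^{10}$.*

We prove this in Section 5.

## 4 Applications

### 4.1 Unconditional measures

**Proposition 4.1.** *If $\mu$ is isotropic, log-concave, and unconditional in the standard basis, then $\eta_\mu(\sigma)\le4\sigma$.*

The proof is in Section 6. Every unconditional log-concave measure has an invertible linear image of this form. Theorem 3.1 with $b=1$ therefore gives the following.

**Theorem 4.2.** *For every $n$, every unconditional log-concave probability measure $\mu$ on $\mathbb R^n$, and every $p>1$,*
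$$\|M_\mu f\|_p\lesssim\Big(\frac p{p-1}\Big)^{10}\|f\|_p.$$

This theorem does not use KLS.

### 4.2 General log-concave measures

We first convert deficits into certificates.

**Lemma 4.3.** *Let $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_n)\succ0$ in some orthonormal basis. For every $\sigma>0$ there is a certificate $V$ at noise level $\sigma$ with*
$$\sigma^2\,\mathbb E\langle V,\Lambda V\rangle\le2\sum_i\lambda_i\,d_i\big(\sigma^{-2}\Lambda/\lambda_i\big).$$

Our estimation lower bound controls the right-hand side.

**Theorem 4.4.** *Let $\mu$ be isotropic and log-concave. For every orthonormal basis, every diagonal $S\succ0$, and every $t\ge1$,*
$$\sum_{i:\,S_i=t}d_i(S)\ \lesssim\ |\{k:S_k>t^2\}|+t^{-8/7}\sum_{k:\ t^{5/7}\le S_k\le t^2}S_k.$$

Together, these give our result for general bodies.

**Theorem 4.5.** *For every $p>17/12$ there is $C_p<\infty$ such that, for every $n$ and every centered log-concave probability measure $\mu$ on $\mathbb R^n$,*
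$$\|M_\mu f\|_p\le C_p\|f\|_p.$$
*In particular, this holds for $M_K$ whenever $K$ is a symmetric convex body.*

These three statements are proved in Section 7.

## 5 Proof of the main reduction

### 5.1 From certificates to impossibility of detection

**Lemma 5.1.** *Let $h\in\mathcal A$ satisfy $\inf h>0$ and $\int|\nabla h|^2/h<\infty$. For $r,s>0$, let $u(y)=\mathbb E\,h(y+rX+sG)$. Then*
$$\int\frac{(\Delta u)^2}{u}\le\frac{\eta_\mu(s/r)}{s^2}\int\frac{|\nabla h|^2}{h}.$$

*Proof.* Let $V$ be a certificate at noise level $s/r$, and write $\xi=rX+sG$. Testing with $\phi(x)=h(y+rx)$ gives $r\Delta u(y)=\mathbb E\langle V,\nabla h(y+\xi)\rangle$. By Cauchy–Schwarz,
$$r^2\frac{(\Delta u(y))^2}{u(y)}\le\mathbb E\,\frac{\langle V,\nabla h(y+\xi)\rangle^2}{h(y+\xi)}.$$
The integral of the right-hand side over $y$ is $\mathbb E\langle V,\Lambda V\rangle$, where $\Lambda=\int\nabla h\nabla h^{\mathsf T}/h$. Now optimize over $V$. ∎

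### 5.2 Proof of Theorem 3.1, part 1

Since $\eta_\mu\le1$, the hypothesis holds for all $\sigma>0$. Fix a smooth compactly supported $\varphi$ with $0\le\varphi\le1$, and a level $0<a\le1/4$. Put $L=\log(e/a)$. We will show that, for a universal constant $C$,
$$|\{M_\mu\varphi>Ca\}|\lesssim AL^7a^{-p_b}\|\varphi\|_1.\tag{2}$$
Part 1 then follows for open sets by monotone convergence, and for measurable sets by outer regularity.

For $r,s\ge0$, define
$$h_s(y)=a+\mathbb E\,\varphi(y+sG),\qquad u_{r,s}(y)=\mathbb E\,h_s(y+rX),\qquad I(s)=\int\frac{|\nabla h_s|^2}{h_s}.$$
Note that $u_{r,s}\ge a$.

**Two entropy bounds.** Let $\Phi(z)=z\log(z/a)-z+a$, which is nonnegative. The heat equation $\partial_sh_s=s\Delta h_s$ gives de Bruijn's identity $\frac d{ds}\int\Phi(h_s)=-sI(s)$. Also $\Phi(h_0)\le L\varphi$, and $I$ is nonincreasing by Cauchy–Schwarz. Hence
$$\sum_{s\text{ dyadic}}s^2I(s)\lesssim\int_0^\infty sI(s)\,ds\le L\|\varphi\|_1.\tag{3}$$

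Next, $s\nabla h_s(y)/h_s(y)$ is the mean of the law with density $h_0(y+s\,\cdot)/h_s(y)$ relative to the standard Gaussian. This density is at most $e^L$. By (F5),
$$s|\nabla h_s|\le\sqrt{2L}\,h_s.\tag{4}$$

**The scales.** Put $\kappa=4L^{3/2}$. Choose dyadic numbers $\sigma_0,\sigma_1$ with
$$a^{1/(2-b)}\le\sigma_0<2a^{1/(2-b)},\qquad\kappa\le\sigma_1<2\kappa.$$
Then $a\le\sigma_0\le1$, and there are $O(L)$ dyadic numbers in $[\sigma_0,\sigma_1]$. In the next two paragraphs, $\sigma$ ranges over these numbers, $\rho$ ranges over all dyadic numbers, and $s=\sigma\rho$. We remove four exceptional sets.

**Changing the radius.** By (F1), for $v\ne0$ and $c>0$,
$$\mathbb E\big(|\langle v,X\rangle|-c\big)_+\le e|v|e^{-c/|v|}.$$
Take $v=\nabla h_s(z)$ and $c=\kappa h_s(z)/s$. By (4), $x=c/|v|\ge2L$, so $e^{-x}\le e^{-L}\cdot2/x$. The bound is therefore at most
$$\frac{2a|v|^2}{c}\le as\,\frac{|\nabla h_s(z)|^2}{h_s(z)}.$$
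Since $\partial_ru_{r,s}(y)=\mathbb E\langle\nabla h_s(y+rX),X\rangle$, Jensen's inequality and translation invariance give
$$\int\Big(|\partial_ru_{r,s}|-\frac\kappa s u_{r,s}\Big)_+dy\le as\,I(s).$$

Let $\Omega_1$ be the set of $y$ for which some pair $(\sigma,\rho)$ satisfies
$$\int_0^{2\rho}\Big(|\partial_ru_{r,s}(y)|-\frac\kappa su_{r,s}(y)\Big)_+dr>\frac aL.$$
Markov's inequality, (3), and $\sigma\ge a$ give
$$|\Omega_1|\le\frac La\sum_\sigma\frac{2a}\sigma\sum_\rho s^2I(s)\lesssim\frac{L^3}a\|\varphi\|_1.$$
Outside $\Omega_1$, for all $r,r'\in[0,2\rho]$,
$$|\log u_{r,s}-\log u_{r',s}|\le\frac{\kappa|r-r'|}s+\frac1L.\tag{5}$$

**Changing the noise.** Let $r\in[\rho,2\rho]$ and $x\in[s,2s]$. Then
$$u_{r,x}(y)=\mathbb E\,h_{x'}(y+rX+sG/2),\qquad x'=\sqrt{x^2-s^2/4}\ge s/2.$$
Lemma 5.1 gives $\int(\Delta u_{r,x})^2/u_{r,x}\le4A\sigma^bs^{-2}I(s/2)$. Since $\partial_x\sqrt{u_{r,x}}=x\Delta u_{r,x}/(2\sqrt{u_{r,x}})$, integration in $x$ yields
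$$\big\|\sqrt{u_{r,s}}-\sqrt{u_{r,2s}}\big\|_2^2\le4A\sigma^bs^2I(s/2).\tag{6}$$

For each $(\sigma,\rho)$, choose an $s/(\kappa L)$-net of $[\rho,2\rho]$ with $O(\kappa L/\sigma)$ points. Let $\Omega_2$ be the set where $|\sqrt{u_{r,s}}-\sqrt{u_{r,2s}}|>\sqrt a/L$ for some $(\sigma,\rho)$ and some $r$ in its net. By (3) and (6),
$$|\Omega_2|\lesssim\frac{L^2}a\sum_\sigma\frac{\kappa L}\sigma\,A\sigma^b\,L\|\varphi\|_1\lesssim AL^7a^{-1}\sigma_0^{b-1}\|\varphi\|_1.$$

Outside $\Omega_1\cup\Omega_2$, comparison with the nearest net point using (5) gives
$$|\log u_{r,s}-\log u_{r,2s}|\le6/L\qquad(r\in[\rho,2\rho],\ \sigma<\sigma_1).$$
Sum this over the $O(L)$ values of $\sigma$, and then apply (5) with $\sigma=\sigma_1$ and $r'=0$. We obtain
$$u_{r,\sigma_0\rho}\lesssim u_{r,\sigma_1\rho}\lesssim h_{\sigma_1\rho}\qquad(r\in[\rho,2\rho]).\tag{7}$$

**The heat maximal function.** Let $\Omega_3=\{\sup_sh_s>2a\}$. Applying (F4) to $\varphi$ with $q=1+1/L$ gives $|\Omega_3|\lesssim La^{-1}\|\varphi\|_1$.

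**The finest scales.** For dyadic $\sigma\le\sigma_0$ and dyadic $\rho$, let $v_r=u_{r,\sigma\rho/2}-u_{r,\sigma\rho}$. Its Fourier transform is $\widehat\varphi(\xi)\,m(r\xi)\,\omega(\sigma\rho|\xi|)$, where
$$m(\xi)=\mathbb E\,e^{i\langle\xi,X\rangle},\qquad\omega(x)=e^{-x^2/8}-e^{-x^2/2}.$$
The fundamental theorem of calculus gives
$$\sup_{\rho\le r\le2\rho}v_r^2\le v_\rho^2+\int_\rho^{2\rho}\Big(\frac{v_r^2}{\sigma\rho}+\sigma\rho(\partial_rv_r)^2\Big)dr.$$
By Plancherel's theorem and (F1), with $x=\sigma\rho|\xi|$,
$$\int\sup_{\rho\le r\le2\rho}v_r^2\,dy\lesssim\sigma\int|\widehat\varphi(\xi)|^2\,\omega(x)^2(1+x^{-2})\,d\xi.$$
The sum of the right-hand side over dyadic $\rho$ is $O(\sigma\|\varphi\|_2^2)$. Taking square roots and summing over dyadic $\sigma\le\sigma_0$, we get
$$\Big\|\sup_\rho\sup_{\rho\le r\le2\rho}|u_{r,0}-u_{r,\sigma_0\rho}|\Big\|_2^2\lesssim\sigma_0\|\varphi\|_1.$$
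The set $\Omega_4$ where this supremum exceeds $a$ therefore has measure $O(a^{-2}\sigma_0\|\varphi\|_1)$.

Outside the four sets, (7) gives $M_\mu\varphi\le\sup_ru_{r,0}\lesssim a$. By the choice of $\sigma_0$, both $a^{-1}\sigma_0^{b-1}$ and $a^{-2}\sigma_0$ are $O(a^{-p_b})$. This proves (2). ∎

### 5.3 Proof of Theorem 3.1, part 2

Let $f\ge0$ and $\tau>0$, and put $D_j=\{f>2^j\tau\}$. Then $f\le\tau+\sum_{j\ge0}2^{j+1}\tau\mathbf 1_{D_j}$. Hence
$$\{M_\mu f>5\tau\}\subseteq\bigcup_{j\ge0}\big\{M_\mu\mathbf 1_{D_j}>2^{-j}(j+1)^{-2}\big\}.$$
Apply part 1, multiply by $p\tau^{p-1}$, and integrate in $\tau$. This gives
$$\|M_\mu f\|_p^p\lesssim5^pA\sum_{j\ge0}2^{-j(p-p_b)}(j+1)^{2p_b+7}\,\|f\|_p^p.$$
The series converges for $p>p_b$. For $b=1$ its sum is $O\big((p/(p-1))^{10}\big)$. ∎

## 6 Proof of the bound for unconditional measures

*Proof of Proposition 4.1.* Let $Y=X+\sigma G$ and $V=\mathbb E[G\mid Y]/\sigma$. This is a certificate, and $\mathbb E\,VV^{\mathsf T}$ is diagonal by sign symmetry. It suffices to show that $\mathbb E(\mathbb E[G_i\mid Y])^2\le4\sigma$ for each $i$.

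Given the other coordinates of $X$, the law of $X_i$ is even and unimodal. It is therefore a mixture of uniform laws on intervals $[-\ell,\ell]$. By Fatou's lemma and (F1),
$$\mathbb E\,\frac1{2\ell}\le\liminf_{x\downarrow0}\frac{\mathbb P(|X_i|\le x)}{2x}\le1.$$

Reveal $\ell$ and all coordinates of $X$ and $G$ other than the $i$th. This can only increase the second moment of the conditional expectation of $G_i$. Work conditionally on these variables, and set $\chi(x)=\min\{1,(\ell-|x|)/\sigma\}$, which vanishes at $\pm\ell$. Integrating by parts in $G_i$ and in $X_i$ shows that, for smooth compactly supported $\psi$,
$$\mathbb E[G_i\psi(Y_i)]=\sigma\,\mathbb E\,\psi'(Y_i)=\mathbb E\big[\big((1-\chi(X_i))G_i-\sigma\chi'(X_i)\big)\psi(Y_i)\big].$$
The factor multiplying $\psi(Y_i)$ on the right has second moment at most $2\,\mathbb P(|X_i|>\ell-\sigma)\le2\sigma/\ell$. Hence $\mathbb E(\mathbb E[G_i\mid Y_i])^2\le2\sigma/\ell$. Averaging over the revealed variables gives $4\sigma$. ∎

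## 7 Proofs of the bounds for general measures

### 7.1 Proof of Theorem 4.5 given Lemma 4.3 and Theorem 4.4

Fix $0<\sigma\le1$, and put $t=\sigma^{-2}$. Every positive semidefinite matrix of trace one is dominated by a matrix $\Lambda$ with dyadic eigenvalues $\lambda_k$ and trace at most $3$. Work in an eigenbasis of $\Lambda$.

For each dyadic $\alpha$, apply Theorem 4.4 to $S=t\Lambda/\alpha$ and multiply by $\alpha$. Summing over $\alpha$ gives
$$\sum_i\lambda_i\,d_i(t\Lambda/\lambda_i)\lesssim\sum_k\Big(\sum_{\alpha<\lambda_k/t}\alpha+t^{-1/7}\lambda_k\,\big|\{\alpha:t^{-2/7}\le\lambda_k/\alpha\le t\}\big|\Big)\lesssim t^{-1/7}\log(et).$$
By Lemma 4.3,
$$\eta_\mu(\sigma)\lesssim\sigma^{2/7}\log(e/\sigma).$$
Thus Theorem 3.1 applies for every $b<2/7$, with $A$ depending only on $b$. As $b\uparrow2/7$, the exponent $p_b$ decreases to $17/12$. ∎

### 7.2 From deficits to certificates: proof of Lemma 4.3

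Fix $i$. Put $S=\sigma^{-2}\Lambda/\lambda_i$, $d_i=d_i(S)$, and $Y=X+S^{-1/2}G$. The posterior of $X$ given $Y$ is $S$-strongly log-concave. By (F2), the bilinear form
$$\mathcal Q(\psi,\psi')=\mathbb E\langle\nabla\psi(X),S^{-1}\nabla\psi'(X)\rangle-\mathbb E\operatorname{Cov}(\psi(X),\psi'(X)\mid Y)$$
is positive semidefinite. Moreover, $\mathcal Q(x_i,x_i)=d_i/S_i$. For $\psi\in\mathcal A$, Cauchy–Schwarz for $\mathcal Q$ gives
$$\big|S_i^{-1}\mathbb E\,\partial_i\psi(X)-\mathbb E\operatorname{Cov}(\psi(X),X_i\mid Y)\big|\le\sqrt{d_i/S_i}\ \|S^{-1/2}\nabla\psi\|_{L^2(\mu)}.$$

Since $Y_i-X_i$ is centered and independent of $X$, the covariance term equals $\mathbb E\big[\psi(X)(Y_i-\mathbb E[X_i\mid Y])\big]$. By (1), its absolute value is at most $\sqrt{d_i/S_i}\,\|\psi\|_{L^2(\mu)}$. Therefore
$$|\mathbb E\,\partial_i\psi(X)|^2\le2S_id_i\big(\|\psi\|_{L^2(\mu)}^2+\|S^{-1/2}\nabla\psi\|_{L^2(\mu)}^2\big).$$
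The Riesz representation theorem provides a function $v_i$ and a vector field $w_i$ such that
$$\mathbb E_\mu\partial_i\psi=\mathbb E_\mu\big[v_i\psi+\langle w_i,\nabla\psi\rangle\big],\qquad\mathbb E_\mu\big[v_i^2+|w_i|_S^2\big]\le2\sigma^{-2}d_i.\tag{8}$$

Now apply (8) to $\psi(x)=\mathbb E\,\partial_i\phi(x+\sigma G)$, whose gradient is $\sigma^{-1}\mathbb E[G_i\nabla\phi(x+\sigma G)]$. Summing over $i$ shows that
$$V=(v_1(X),\dots,v_n(X))+\sigma^{-1}\sum_iG_iw_i(X)$$
is a certificate. Since $G$ is independent of $X$,
$$\mathbb E\langle V,\Lambda V\rangle=\sum_i\mathbb E_\mu\big[\lambda_iv_i^2+\sigma^{-2}\langle w_i,\Lambda w_i\rangle\big]\le2\sigma^{-2}\sum_i\lambda_id_i.\qquad∎$$

### 7.3 Posterior means and quantile couplings

The first lemma says that at low SNR the posterior mean is nearly Gaussian. It is our only use of KLS.

**Lemma 7.1.** *Let $R$ be a possibly rectangular matrix with $\|R\|_{\mathrm{op}}^2\le\varepsilon$. Let $O=RX+G'$, with $G'$ standard Gaussian and independent of $X$. For every unit vector $\theta$,*
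$$\mathbb E\big\langle\theta,\ \mathbb E[X\mid O]-R^{\mathsf T}G'\big\rangle^2\lesssim\varepsilon^2.$$

*Proof.* For bounded measurable $q$, let $\psi(x)=\mathbb E\,q(Rx+G')$ and
$$z=\mathbb E\nabla\psi(X)=\mathbb E[q(O)R^{\mathsf T}G'].$$
We have $\nabla^2\psi(x)=R^{\mathsf T}\,\mathbb E[(G'G'^{\mathsf T}-\mathrm{Id})\,q(Rx+G')]\,R$. Bessel's inequality gives $\mathbb E\|\nabla^2\psi(X)\|_{\mathrm{HS}}^2\le2\varepsilon^2\,\mathbb E\,q(O)^2$. Applying (F3) twice,
$$\operatorname{Var}\big(\psi(X)-\langle z,X\rangle\big)\lesssim\mathbb E|\nabla\psi(X)-z|^2\lesssim\varepsilon^2\,\mathbb E\,q(O)^2.$$
By isotropy,
$$\mathbb E\big[q(O)\langle\theta,X-R^{\mathsf T}G'\rangle\big]=\operatorname{Cov}\big(\langle\theta,X\rangle,\ \psi(X)-\langle z,X\rangle\big).$$
Since $q$ is arbitrary, $\mathbb E[\langle\theta,X-R^{\mathsf T}G'\rangle\mid O]$ has $L^2$ norm $O(\varepsilon)$.

Finally, $R^{\mathsf T}(\mathbb E[G'\mid O]-G')=R^{\mathsf T}R(X-\mathbb E[X\mid O])$. The inner product of this vector with $\theta$ has $L^2$ norm at most $\varepsilon$. The triangle inequality finishes the proof. ∎

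For a smooth convex function $W$, write
$$D_W(x,y)=W(x)-W(y)-\langle\nabla W(y),x-y\rangle\ge0$$
for its Bregman divergence. For a positive density $\nu$ on $\mathbb R^d$, let $\Psi_\nu:(0,1)^d\to\mathbb R^d$ be the conditional quantile map. Its $k$th coordinate at $u$ is the $u_k$-quantile of the $k$th variable, given the values already assigned to the earlier ones.

**Lemma 7.2.** *Let $\nu=e^{-W}$ be the convolution of a log-concave probability measure with a nondegenerate Gaussian. Let $\nu'$ be a random measure of the same form, with the same Gaussian, such that $\mathbb E\nu'=\nu$.*

*Let $B$ be a possibly empty initial segment of the coordinates. Independently of $\nu'$, draw $U$ uniformly from $(0,1)^d$, and obtain $U'$ by resampling its coordinates in $B$. Then*
$$\mathbb E\,D_W\big(\Psi_{\nu'}(U'),\Psi_\nu(U)\big)\le|B|+\mathbb E\operatorname{KL}(\nu'\Vert\nu).$$

*Proof.* Put $Y=\Psi_\nu(U)$, $Y'=\Psi_{\nu'}(U')$, and $F=B^c$. Given $\nu'$, $U'_B$ and $Y_{<k}$, we can write $Y'_k=\tau_k(Y_k)$.

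For $k\in B$, the function $\tau_k$ is constant. For $k\in F$, it is increasing and $C^1$, and its derivative is the ratio of the two conditional densities. Thus, for $k\in F$,
$$\mathbb E\log\tau_k'(Y_k)=\mathsf h(Y'_k\mid Y'_{<k},\nu')-\mathsf h(Y_k\mid Y_{<k}).\tag{9}$$

Integration by parts in $y_k$ gives $\mathbb E[\partial_kW(Y)Y'_k]=\mathbb E\,\tau'_k(Y_k)$. This is justified because $\partial_kW(Y)$ and $Y'_k$ are square-integrable and $\tau'_k\ge0$. Similarly, $\mathbb E[\partial_kW(Y)Y_k]=1$.

Both $Y$ and $Y'$ have law $\nu$, so $\mathbb E\,W(Y')=\mathbb E\,W(Y)$. Using $1-x\le-\log x$ and (9), we get
$$\mathbb E\,D_W(Y',Y)=\sum_k\big(1-\mathbb E\,\tau'_k(Y_k)\big)\le|B|+\mathsf h(Y_F\mid Y_B)-\mathsf h(Y'_F\mid Y'_B,\nu').$$
By concavity of entropy, $\mathsf h(Y_B)\ge\mathsf h(Y'_B\mid\nu')$. The last difference is therefore at most $\mathsf h(\nu)-\mathbb E\,\mathsf h(\nu')=\mathbb E\operatorname{KL}(\nu'\Vert\nu)$. ∎

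### 7.4 Proof of Theorem 4.4

Set
$$\sigma=t^{-1/2},\qquad\varepsilon=t^{-1/7},\qquad\beta=2\sigma/\sqrt\varepsilon=2\varepsilon^3.$$
Partition the coordinates into
$$H=\{k:S_k>t^2\},\qquad B=\{k:\varepsilon^2t\le S_k\le t^2\},\qquad F=\{k:S_k<\varepsilon^2t\}.$$
Let $T=\{i:S_i=t\}\subseteq B$, and put $\mathcal M=\frac\varepsilon t\sum_{k\in B}S_k$. We must show that $\sum_{i\in T}d_i(S)\lesssim|H|+\mathcal M$. Observe that
$$\beta|B|\le2\mathcal M,\qquad\varepsilon|T|\le\mathcal M.\tag{10}$$
If $\beta>1/2$, the claim follows from (10) and $d_i\le1$. So assume $\beta\le1/2$.

The plan is to move the observation to a nearby point at which its potential is almost flat in the directions of $T$. We then show that flatness forces a small gradient, and hence a small deficit.

**Revealing side information.** Give the statistician the additional observation $O=\sqrt\varepsilon X+G'$, with independent noise. This can only increase the deficits. From now on, densities and entropies are conditional on $O$, and expectations include the average over $O$.

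Let $e^{-\widetilde W}$ be the conditional density of $Y=X+S^{-1/2}G$. Differentiating the Gaussian convolution gives
$$\nabla\widetilde W(Y)=S\big(Y-\mathbb E[X\mid Y,O]\big),\qquad\nabla^2\widetilde W(Y)=S-S\operatorname{Cov}(X\mid Y,O)\,S.$$
The first identity and (1) give
$$\sum_{i\in T}d_i(S)\le\sigma^2\,\mathbb E|\nabla_T\widetilde W(Y)|^2.$$
The second identity and (F2) give
$$\operatorname{diag}\Big(\frac{\varepsilon S_k}{\varepsilon+S_k}\Big)\preceq\nabla^2\widetilde W\preceq S.\tag{11}$$

**Removing the coordinates in $H$.** Let $\nu=e^{-W}$ be the conditional density of $Y_{H^c}$. Then $\nabla_TW(Y_{H^c})=\mathbb E[\nabla_T\widetilde W(Y)\mid Y_{H^c},O]$. Apply (F2) to the law of $Y_H$ given $(Y_{H^c},O)$. With subscripts denoting blocks of the Hessian, this gives
$$\mathbb E|\nabla_T\widetilde W|^2-\mathbb E|\nabla_TW|^2\le\mathbb E\operatorname{tr}\big(\widetilde W_{TH}\widetilde W_{HH}^{-1}\widetilde W_{HT}\big)\le t|H|.$$
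The last step holds because the matrix inside the trace has rank at most $|H|$ and is dominated by $\widetilde W_{TT}\preceq t\,\mathrm{Id}$.

We now discard the coordinates in $H$. The same calculation as above shows that $W$ satisfies (11) on the remaining coordinates. Set $\zeta=\sigma\nabla_TW$, regarded as a vector supported on $T$. It remains to prove that
$$\mathbb E|\zeta(Y)|^2\lesssim\mathcal M\qquad\text{when }Y\sim\nu\text{ given }O.\tag{12}$$

The function $x\mapsto D_W(x,y)$ is nonnegative and has Hessian at most $S$. Minimizing its quadratic upper bound gives the first inequality below, and the second follows from the first and the same upper bound:
$$|\nabla W(x)-\nabla W(y)|_{S^{-1}}^2\le2D_W(x,y),\qquad D_W(x+z,y)\le2D_W(x,y)+|z|_S^2.\tag{13}$$

**A second posterior.** Draw a fresh sample $\widetilde X$ from the law of $X$ given $O$. Let $g$ be an independent standard Gaussian vector supported on $T$, and put $O'=\sqrt\varepsilon\,\widetilde X_T+g$.

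Let $\nu'$ be the law of $\widetilde X_{H^c}$ given $(O,O')$, convolved with the Gaussian of covariance $S^{-1}$. Then $\mathbb E[\nu'\mid O]=\nu$. Data processing and (F5) give
$$\mathbb E\operatorname{KL}(\nu'\Vert\nu)\le\varepsilon|T|/2.\tag{14}$$

Let $m$ and $m'$ be the means of $\nu$ and $\nu'$. The pair $(\widetilde X,O)$ has the same law as $(X,O)$. Apply Lemma 7.1 to $\widetilde X$, first with the observation $O$ and then with $(O,O')$. Subtracting the two approximations, we find
$$\mathbb E\,(m'-m-\sqrt\varepsilon\,g)_k^2\lesssim\varepsilon^2\qquad\text{for every }k.\tag{15}$$

**Coupling the posteriors.** Order the coordinates with $B$ first. Take $U,U'$ as in Lemma 7.2, independently of everything above, and define
$$Y=\Psi_\nu(U),\qquad Y^0=\Psi_\nu(U'),\qquad Y^1=\Psi_{\nu'}(U').$$
Apply Lemma 7.2 once with $B$ and once with the empty set. By (14),
$$\mathbb E\,D_W(Y^1,Y)\le|B|+\varepsilon|T|/2,\qquad\mathbb E\,D_W(Y^1,Y^0)\le\varepsilon|T|/2.\tag{16}$$

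For $k\in F$, we have $S_k\le(1+\varepsilon t)\frac{\varepsilon S_k}{\varepsilon+S_k}$, and $\varepsilon t\ge1$. The lower bound in (11) therefore gives
$$\mathbb E|(Y^1-Y^0)_F|_S^2\le2(1+\varepsilon t)\,\mathbb E\,D_W(Y^1,Y^0)\le2\varepsilon^2t|T|.\tag{17}$$

Let $\overline Y^0$ and $\overline Y^1$ be the averages of $Y^0$ and $Y^1$ over $U'_B$ alone. Their $B$-coordinates are exactly $m_B$ and $m'_B$. Define
$$Z=(1-\beta)Y+\beta\overline Y^0,\qquad\mathcal E=\beta\big(\sqrt\varepsilon\,g-\overline Y^1+\overline Y^0\big).$$
Then $g$ is independent of $(O,Y,Z)$, and
$$Z+2\sigma g=(1-\beta)Y+\beta\overline Y^1+\mathcal E.$$

To bound $\mathcal E$, use (15) on $B$, and use (17) with Jensen's inequality on $F$. Since $\beta^2=4/(\varepsilon t)$,
$$\mathbb E|\mathcal E|_S^2\lesssim\frac1{\varepsilon t}\Big(\varepsilon^2\sum_{k\in B}S_k+\varepsilon^2t|T|\Big)\lesssim\mathcal M.$$
By (13), convexity of $D_W(\cdot,Y)$, (16), and (10),
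$$\delta:=\mathbb E\,D_W(Z+2\sigma g,Y)\le2\beta\,\mathbb E\,D_W(Y^1,Y)+\mathbb E|\mathcal E|_S^2\lesssim\mathcal M.\tag{18}$$

**Flatness near $Z$.** Put $Z'=Z+\sigma g$ and $N(x)=\sigma^2W_{TT}(x)$, so that $0\preceq N\preceq\mathrm{Id}$.

The function $c\mapsto\mathbb E\,D_W(Z+cg,Y)$ is even, convex, and nonnegative, so it is nondecreasing for $c\ge0$. It differs from $c\mapsto\mathbb E\,W(Z+cg)$ by a constant. Hence
$$\mathbb E\,D_W(Z',Y)\le\delta,\qquad\mathbb E[W(Z')-W(Z)]\le\delta.\tag{19}$$
Gaussian integration by parts and convexity of $W$ also give
$$\mathbb E\operatorname{tr}N(Z')=\mathbb E\langle\sigma g,\nabla W(Z')\rangle\le\mathbb E[W(Z+2\sigma g)-W(Z')]\le\delta.\tag{20}$$

**The relative entropy of $Z'$.** The map $Y\mapsto Z$ is triangular. Its diagonal derivative is $1-\beta$ for $k\in B$.

For $k\in F$, write $Y^0_k=\tau_k(Y_k)$ as in the proof of Lemma 7.2. The average of $\tau_k$ over $U'_B$ is finite almost everywhere and increasing. By Tonelli's theorem, it is locally absolutely continuous with derivative $\mathbb E_{U'_B}\tau'_k$. By concavity of the logarithm,
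$$\log\frac{\partial Z_k}{\partial Y_k}=\log\big(1-\beta+\beta\,\mathbb E_{U'_B}\tau'_k\big)\ge\beta\,\mathbb E_{U'_B}\log\tau'_k.$$
The right-hand side has mean zero by (9), because $Y^0$ and $Y$ both have law $\nu$. Changing variables one coordinate at a time, we obtain
$$\mathsf h(Z')\ge\mathsf h(Z)\ge\mathsf h(Y)+|B|\log(1-\beta)\ge\mathsf h(Y)-2\beta|B|.$$
Convexity gives $\mathbb E\,W(Z)\le\mathbb E\,W(Y)=\mathsf h(Y)$. Together with (19), this yields
$$\mathbb E\,W(Z')-\mathsf h(Z')\le\delta+2\beta|B|.\tag{21}$$

**A gradient step.** Consider $\Theta(x)=x-\frac\sigma2\zeta(x)$. With the coordinates outside $T$ fixed, this is the identity minus a $\frac12$-Lipschitz map. It is therefore a diffeomorphism, and
$$\log\det\nabla\Theta=\log\det(\mathrm{Id}-N/2)\ge-\operatorname{tr}N.$$
The upper bound in (11) gives $W(\Theta(x))\le W(x)-\frac38|\zeta(x)|^2$.

The relative entropy of $\Theta(Z')$ with respect to $\nu$ is nonnegative. Using (20) and (21),
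$$0\le\mathbb E\,W(\Theta(Z'))-\mathsf h(\Theta(Z'))\le2\delta+2\beta|B|-\tfrac38\,\mathbb E|\zeta(Z')|^2.$$
By (10) and (18), this gives $\mathbb E|\zeta(Z')|^2\lesssim\mathcal M$.

Finally, (13) and (19) give $\mathbb E|\zeta(Z')-\zeta(Y)|^2\le2\delta\lesssim\mathcal M$. This proves (12), and with it Theorem 4.4. ∎

## Appendix A. Background facts

**(F1) One-dimensional marginals** [16, Section 5]. If $X$ is isotropic and log-concave and $|\theta|=1$, then $\langle\theta,X\rangle$ has a log-concave density $q\le1$, and $\mathbb P(|\langle\theta,X\rangle|>x)\le e^{1-x}$ for $x\ge0$. Consequently, $q(x)$ and $xq(x)$ have universally bounded total variation. As in [3], the function $m(\xi)=\mathbb E\,e^{i\langle\xi,X\rangle}$ therefore satisfies
$$|m(\xi)|\lesssim|\xi|^{-1},\qquad|\langle\xi,\nabla m(\xi)\rangle|\lesssim1.$$

**(F2) The Brascamp–Lieb inequality** [14]. For a probability density $e^{-W}$ with $W$ smooth and $\nabla^2W\succ0$,
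$$\operatorname{Var}\psi\le\mathbb E\langle\nabla\psi,(\nabla^2W)^{-1}\nabla\psi\rangle.$$
A density is *$S$-strongly log-concave* if it is a log-concave function times $e^{-|x|_S^2/2}$. For such a density, $\operatorname{Var}\psi\le\mathbb E\langle\nabla\psi,S^{-1}\nabla\psi\rangle$. In particular, its covariance is at most $S^{-1}$.

**(F3) The KLS theorem** (conjectured in [11], proved in [2, 6, 19]). There is a universal $C$ such that every isotropic log-concave $X$ and every locally Lipschitz $\psi$ satisfy $\operatorname{Var}\psi(X)\le C\,\mathbb E|\nabla\psi(X)|^2$.

**(F4) The heat maximal inequality** [21, 22]. For $q>1$, Rota's theorem and Doob's inequality give
$$\Big\|\sup_{s>0}\mathbb E|f(\cdot+sG)|\Big\|_q\le\frac q{q-1}\|f\|_q.$$

**(F5) Gaussian relative entropy.** If $\gamma$ is the standard Gaussian measure, then every law $\pi$ with mean $z$ satisfies $|z|^2\le2\operatorname{KL}(\pi\Vert\gamma)$. If $\xi$ is independent of $G$, then the mutual information between $\xi$ and $\xi+G$ is at most $\mathbb E|\xi|^2/2$.
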